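\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\PP{{\mathbf P}}
\def\CC{\mathbb C}
\def\OO{\mathcal O}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{The ranks of the quadrics containing a general curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Given a smooth complex curve $C$ of genus $g$ and a linear series $\ell=(L,V)\in G^r_d(C)$, the quadrics containing the image of $C$ in $\PP^r$ form the kernel $I_2(\ell)$ of the multiplication map
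$$\mu_2(\ell):\Sym^2V\longrightarrow H^0(C,L^{\otimes 2}).$$
If $\rho(g,r,d):=g-(r+1)(g-d+r)\geq 0$, the stack $\mathfrak G^r_d$ of pairs $[C,\ell]$ has a unique component dominating $\cM_g$ (cf. \cite{G}, \cite{FL}, \cite{EH3}). By a \emph{general pair} we mean a general point of this component. The \emph{Maximal Rank Theorem} for quadrics asserts that $\mu_2(\ell)$ is injective or surjective for a general pair (cf. \cite{B}, \cite{JP}, \cite{LOTZ}; see \cite{La} for hypersurfaces of any degree). It determines the dimension of $I_2(\ell)$, but says nothing about the ranks of its elements. For $3\leq k\leq r+1$ one considers the projective scheme
$$Q_k(C,\ell):=\bigl\{[F]\in\PP I_2(\ell):\rk(F)\leq k\bigr\},$$
whose expected dimension is
$$q(g,r,d,k):=\binom{r+2}{2}-\binom{r-k+2}{2}-(2d+2-g).$$

The question whether this is the actual dimension has a long history. Andreotti and Mayer \cite{AM} treated the quadrics of rank $4$ through a canonical curve in their work on the Schottky problem. Kad{\i}k\"oyl\"u \cite{K} gave a positive answer for all $k$ when $g-d+r\leq1$. For series of higher speciality the problem has remained open. Farkas and Rim\'anyi \cite{FR}, whose divisors on $\overline{\cM}_g$ depend on it, checked the case $(g,r,d,k)=(24,7,28,6)$ by computer. Robu \cite{R} showed that the series residual to a general pencil lies on no quadric of rank at most $4$. Most recently Lian \cite{Li} settled the case $k=r$, by proving that a general element of $I_2(\ell)$ is a smooth quadric. We answer the question in all cases:

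\begin{theorem}\label{main}
We fix integers $g\geq2$, $r\geq3$ and $d$ with $\rho(g,r,d)\geq0$, and a general pair $[C,\ell]\in\mathfrak G^r_d$. For every $3\leq k\leq r+1$, the scheme $Q_k(C,\ell)$ is empty if $q(g,r,d,k)<0$. Otherwise it is non-empty of pure dimension $q(g,r,d,k)$. When $\rho(g,r,d)=0$, this holds for every $\ell\in G^r_d(C)$.
\end{theorem}

None of the special cases just listed is used in the proof. In particular, for $k=r+1$ we obtain another proof of the Maximal Rank Theorem for quadrics. For arbitrary $k$ we find exactly which ranks occur:

\begin{corollary}\label{ranks}
For a general pair $[C,\ell]$ and $3\leq k\leq r+1$, the space $I_2(\ell)$ contains a quadric of rank exactly $k$ if and only if $\binom{r-k+2}{2}<\dim I_2(\ell)$. In that case $Q_k(C,\ell)$ is arithmetically Cohen--Macaulay of degree
$$\prod_{\alpha=0}^{r-k}\binom{r+1+\alpha}{r+1-k-\alpha}\Big/\binom{2\alpha+1}{\alpha}.$$
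\end{corollary}

When $\rho(g,r,d)=0$ and $q(g,r,d,k)=-1$, the curves carrying a $\mathfrak g^r_d$ that lies on a quadric of rank at most $k$ form a virtual divisor on $\cM_g$. Two infinite series of these are computed in \cite{FR}, Theorems 7.1 and 7.2, and it is conjectured there that all of them are actual divisors. What has to be shown is that the general curve does not satisfy the defining condition. This is a special case of Theorem \ref{main}:

\begin{corollary}\label{divisors}
We fix $a\geq1$ and let $(g,r,k)$ be one of the triples
$$\bigl((4a-1)(9a-1),\ 9a-2,\ 6a\bigr),\qquad \bigl(4(3a+1)(2a+1),\ 8a+3,\ 4a+3\bigr).$$
If $d$ is defined by $\rho(g,r,d)=0$, then no $\mathfrak g^r_d$ on a general curve of genus $g$ lies on a quadric of rank at most $k$.
\end{corollary}

Robu has proposed a stratified form of the Strong Maximal Rank Conjecture of Aprodu and Farkas \cite{AF}. It predicts the dimension of the locus of those $\ell\in G^r_d(C)$ for which $Q_k(C,\ell)$ is too large (see \cite{R}). Theorem \ref{main} proves this prediction whenever $\rho(g,r,d)=0$. For $\rho(g,r,d)>0$ it shows that the locus is a proper subvariety, but we do not determine its dimension.

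To prove Theorem \ref{main} we specialize $C$ to a chain of elliptic curves and follow a quadric $F\in I_2(\ell)$ along the chain. Following a relation among sections through a degeneration is the method of Eisenbud and Harris for the Gieseker--Petri theorem \cite{EH1}; for its use on elliptic chains see \cite{W} and \cite{F}. We record the orders of $F$ in a piecewise linear function and count the monomials of $F$ which attain it, as in the tropical independence method of Jensen and Payne \cite{JP}. Elliptic chains were applied to $\mu_2(\ell)$ in \cite{LOTZ}. The new point is that these monomials also detect the rank of $F$: although they dominate on different components of the chain, any nested family of them produces a non-vanishing minor. This is a valuative counterpart of Conca's description \cite{C} of the initial ideal of a symmetric determinantal variety.

The paper is organized as follows. Section 1 describes the degeneration. In Section 2 we bound from below the number of dominant monomials of a quadric containing the curve, and in Section 3 we bound it from above in terms of the rank. The two bounds are compared in Section 4.

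\section{Quadrics on a chain of elliptic curves}

Throughout the paper we set $s:=g-d+r$ and $\rho:=g-(r+1)s\geq0$. In Sections 1--3 we assume that $s\geq0$. We also fix an integer $e\geq0$, which will be the number of hyperplanes used to cut $Q_k(C,\ell)$.

For $0\leq i\leq g$ we define a sequence $b^i=(b^i_0<\cdots<b^i_r)$, starting from $b^0_j:=j$. If $1\leq i\leq(r+1)s$, we let $j(i)\in\{0,\ldots,r\}$ be the residue of $i-1$ modulo $r+1$, and we obtain $b^i$ from $b^{i-1}$ by lowering the entry of index $j(i)$ by one. If $i>(r+1)s$, we set $b^i:=b^{i-1}$. Thus $b^g_j=j-s$, and each $b^i$ is of one of two types:
\begin{itemize}
\item[(I)] The entries are consecutive, $b^i_0\leq0$ and $b^i_r\geq r-s$.
\item[(II)] The entries omit exactly one integer between $b^i_0$ and $b^i_r$, and we have $b^i_0\leq-1$ and $b^i_r\geq r-s+1$.
\end{itemize}
Type (II) does not occur when $s=0$. We set $a^i_j:=b^i_j+i$, so that $a^0_j=j$ and $a^g_j=d-r+j$.

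We fix an elliptic curve $\CC/(\mathbb Z+\tau\mathbb Z)$ with coordinate $z$, and denote by $\vartheta$ the odd theta function, which has simple zeros at the lattice points. For $1\leq i\leq g$, let $E_i$ be a copy of this curve with marked points $p_{i-1}=0$ and $p_i=u_i$, where $u_i\in\CC$ represents a non-torsion point to be chosen below. We form the chain
$$X:=E_1\cup_{p_1}E_2\cup_{p_2}\cdots\cup_{p_{g-1}}E_g.$$
We put $\kappa_i:=a^{i-1}_{j(i)}$ for $i\leq(r+1)s$ and $\kappa_i:=-1$ otherwise, and set
$$L_i:=\OO_{E_i}\bigl(\kappa_i\cdot p_{i-1}+(d-\kappa_i)\cdot p_i\bigr).$$
Writing $a=a^{i-1}_j$ and $A=a-\kappa_i+1$, we define for $0\leq j\leq r$ the sections
\begin{equation}\label{sections}
\sigma^i_j:=\Bigl(\frac{\vartheta(z)}{\vartheta'(0)}\Bigr)^{a}\Bigl(\frac{\vartheta(z-u_i)}{\vartheta(-u_i)}\Bigr)^{d-1-a}\frac{\vartheta(z-Au_i)}{\vartheta(-Au_i)}\in H^0(E_i,L_i).
\end{equation}
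The factor of automorphy does not depend on $j$, since in each case there are $d$ zeros with sum $(d-\kappa_i)u_i$. By construction $A\neq0$, and $A=1$ precisely when $j=j(i)$. Hence
$$\ord_{p_{i-1}}(\sigma^i_j)=a^{i-1}_j\quad\text{and}\quad\ord_{p_i}(\sigma^i_j)=d-a^i_j.$$
The spaces $V_i:=\langle\sigma^i_0,\ldots,\sigma^i_r\rangle$ therefore define a refined limit $\mathfrak g^r_d$ on $X$, which we call $\ell_0$. The leading coefficient of $\sigma^i_j$ at $p_{i-1}$ equals $1$. We denote by $\lambda^i_j\neq0$ its leading coefficient at $p_i$ in the coordinate $z-u_i$, and set $\gamma^0_j:=1$ and $\gamma^i_j:=\lambda^1_j\cdots\lambda^i_j$.

A \emph{cell} is a pair $m=(j,j')$ with $0\leq j\leq j'\leq r$. It is \emph{diagonal} if $j=j'$. We write $b^i_m:=b^i_j+b^i_{j'}$, $\sigma^i_m:=\sigma^i_j\sigma^i_{j'}$ and $\gamma^i_m:=\gamma^i_j\gamma^i_{j'}$.

\begin{lemma}\label{indep}
Let $\Bbbk\subset\CC$ be a countable field and fix $i$. If $u_i$ lies outside a certain countable set, then for every $n$ the sections $\sigma^i_m$ with $b^{i-1}_m=n$ are linearly independent over $\Bbbk$.
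\end{lemma}

\begin{proof}
Up to a common factor, these sections are the values at $u=u_i$ of functions
$$\Phi_{A,A'}(z,u):=\frac{\vartheta(z-Au)\,\vartheta(z-A'u)}{\vartheta(Au)\,\vartheta(A'u)},$$
where $\{A,A'\}$ runs through distinct pairs of non-zero integers with a fixed sum. Distinct pairs have distinct values of $M:=\max\{|A|,|A'|\}$. For general $z$, the function $\Phi_{A,A'}$ has a pole at $u=1/M$, where all the functions with smaller $M$ are regular. So the $\Phi_{A,A'}$ are linearly independent over $\CC$ as functions of $(z,u)$. Each of their countably many non-trivial $\Bbbk$-linear combinations thus vanishes identically in $z$ for at most countably many $u$.
\end{proof}

We now choose the parameters. First we pick algebraically independent numbers $\eta_{\nu,m}\in\CC$, one for each $1\leq\nu\leq e$ and each cell $m$, and let $\Bbbk_0$ be the field they generate. Given $\Bbbk_{i-1}$, we choose a non-torsion $u_i$ for which Lemma \ref{indep} holds over $\Bbbk_{i-1}$. We let $\Bbbk_i$ be generated over $\Bbbk_{i-1}$ by the $\lambda^i_j$ and by the coordinates of all $\sigma^i_m$ in some basis of $H^0(E_i,L_i^{\otimes2})$.

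Next we smooth $X$. We take a family over $\CC[[t]]$ with equation $zz'=t$ at each node $p_i$, where $z$ and $z'$ lift the chosen coordinates on $E_{i+1}$ and $E_i$. We denote by $K$ the algebraically closed field of Puiseux series, with $\val(t)=1$, and by $C$ the generic fibre over $K$.

\begin{proposition}\label{smoothing}
There is a series $\ell=(L,V)\in G^r_d(C)$ with limit $\ell_0$, such that $[C,\ell]$ lies on the component of $\mathfrak G^r_d$ dominating $\cM_g$.
\end{proposition}

\begin{proof}
By \cite{EH2}, Theorems 3.3 and 3.4, over the versal deformation space $B$ of $X$ there is a scheme $G\to B$ of refined limit $\mathfrak g^r_d$'s. It is compatible with base change, and all its components have dimension at least $\dim B+\rho$.

We claim that its fibre has dimension $\rho$ at $\ell_0$. The $E_i$-aspect of a nearby limit series on $X$ contains, for each $j$, a section vanishing to orders at least $a^{i-1}_j$ at $p_{i-1}$ and $d-a^i_j$ at $p_i$. These orders add up to at least $d-1$, so the sections, and with them the aspect, are determined by the line bundle. If $i\leq(r+1)s$, the orders for $j=j(i)$ add up to $d$ and the line bundle equals $L_i$. Only the last $\rho$ line bundles can move, which proves the claim.

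It follows that every component of $G$ through $\ell_0$ dominates $B$. Moreover, the pull-back of $G$ to our family has dimension at least $\rho+1$ at $\ell_0$, so it is not contained in the central fibre.
\end{proof}

Let $w_j:[0,g+1]\to\mathbb R$ be the continuous function with $w_j(0)=0$ and slope $b^i_j$ on $[i,i+1]$. The integer $i\in\{1,\ldots,g\}$ stands for the component $E_i$, and the interval $(i,i+1)$ for the point $p_i$. The functions $w_j$ are concave, and $w_{j'}-w_j$ is strictly increasing when $j<j'$. For a cell $m=(j,j')$ we put $w_m:=w_j+w_{j'}$.

Given a basis $v_0,\ldots,v_r$ of $V$, we write a non-zero quadric as $F=\sum_mc_mv_m$, with $c_m\in K$ and $v_m=v_jv_{j'}$. We denote by $\bar c_m\in\CC$ the leading coefficient of $c_m$, and set
$$f_m:=w_m-\val(c_m),\qquad\psi:=\max_mf_m,\qquad\cA(x):=\{m:f_m(x)=\psi(x)\}.$$
Here $f_m=-\infty$ if $c_m=0$. We call $\psi$ the \emph{envelope} of $F$.

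\begin{proposition}\label{relations}
There is a basis $v_0,\ldots,v_r$ of $V$ such that every non-zero $F\in I_2(\ell)$ satisfies
\begin{equation}\label{vertex}
\sum_{m\in\cA(i)}\bar c_m\,\gamma^{i-1}_m\,\sigma^i_m=0\in H^0(E_i,L_i^{\otimes2})\quad\text{for }1\leq i\leq g,
\end{equation}
as well as
\begin{equation}\label{edge}
\sum_{m\in\cA(x)}\bar c_m\,\gamma^i_m=0
\end{equation}
for every $0\leq i\leq g$ and every $x\in(i,i+1)$ at which $\psi$ is differentiable.
\end{proposition}

\begin{proof}
We work over a finite extension of $\CC[[t]]$ and extend $p_0$ and $p_g$ to sections $P_0$ and $P_g$. Let $\cL_i$ be the extension of $L$ which restricts to $L_i$ on $E_i$ and has degree $0$ on the other components. We normalize these by $\cL_i=\cL_{i+1}(-d(E_1+\cdots+E_i))$. For $0\neq v\in V$, let $n_i(v)$ be the least rational number for which $t^{n_i(v)}v$ is a regular section of $\cL_i$, and let $0\neq v^i\in V_i$ be the restriction of this section to $E_i$.

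Near a node $p_i$ we choose a generator $\varepsilon$ of $\cL_{i+1}$, so that $z^d\varepsilon$ generates $\cL_i$. We expand $v=\sum_{n\in\mathbb Z}\varphi_nz^n\varepsilon$ with $\varphi_n\in K$. The function
$$\xi\mapsto\val_\xi(v):=\min_n\{\val(\varphi_n)+n\xi\}$$
is concave on $[0,1]$, with initial slope $\ord_{p_i}(v^{i+1})$ and final slope $d-\ord_{p_i}(v^i)$. This gives the standard inequality
\begin{equation}\label{EH}
\ord_{p_i}(v^{i+1})\geq d-\ord_{p_i}(v^i).
\end{equation}
Suppose both sides of (\ref{EH}) equal $a$. Then the single term $\varphi_az^a$ attains the minimum for all $0<\xi<1$. Hence $n_{i+1}(v)-n_i(v)=a-d$. Furthermore, the leading coefficients of $v^i$ and $v^{i+1}$ at $p_i$ both equal $\bar\varphi_a$, up to non-zero factors which depend only on the trivializations.

We choose $0\neq v_j\in V$ vanishing to order at least $j$ along $P_0$ and at least $r-j$ along $P_g$. If $\ord_{p_{i-1}}(v^i_j)\geq a^{i-1}_j$, then $v^i_j\in\langle\sigma^i_j,\ldots,\sigma^i_r\rangle$. Thus $\ord_{p_i}(v^i_j)\leq d-a^i_j$, and (\ref{EH}) gives $\ord_{p_i}(v^{i+1}_j)\geq a^i_j$. By induction, $v^i_j\in\langle\sigma^i_j,\ldots,\sigma^i_r\rangle$ for all $i$. Starting from $P_g$ one finds in the same way that $v^i_j\in\langle\sigma^i_0,\ldots,\sigma^i_j\rangle$. So $v^i_j$ is a multiple of $\sigma^i_j$. In particular, the $v_j$ form a basis and equality holds for them in (\ref{EH}).

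We rescale $v_j$ so that $n_1(v_j)=w_j(1)$ and $v^1_j=\sigma^1_j$. Then, up to additive and multiplicative constants independent of $j$, we have
$$n_i(v_j)=w_j(i)\quad\text{and}\quad v^i_j=\gamma^{i-1}_j\sigma^i_j.$$
With the same proviso, for $x\in(i,i+1)$ and $\xi=i+1-x$ we have $\val_\xi(v_j)=-w_j(x)$, and the initial form of $v_j$ is $\gamma^i_jz^{a^i_j}$. The corresponding statement holds for $i=0$ and $i=g$ as well, since near $p_0$ and $p_g$ the normalized section $v_j$ is a unit times a power of the equation of $P_0$ or $P_g$.

We now take the identity $\sum_mc_mv_m=0$ in $H^0(C,L^{\otimes2})$. Its leading term along $E_i$ is (\ref{vertex}). If $\psi$ is differentiable at $x\in(i,i+1)$, all cells in $\cA(x)$ have the same slope $b^i_m$. The initial form of the identity with respect to $\val_\xi$ is then (\ref{edge}).
\end{proof}

From now on this basis is fixed. For $1\leq\nu\leq e$ we set $x_\nu:=\nu/(e+1)\in(0,1)$ and introduce the hyperplane
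$$H_\nu:=\Bigl\{F:\sum_m\eta_{\nu,m}\,t^{-w_m(x_\nu)}c_m=0\Bigr\}\subset\Sym^2V.$$
Taking leading terms, we see that a non-zero $F\in H_\nu$ satisfies
\begin{equation}\label{hyper}
\sum_{m\in\cA(x_\nu)}\eta_{\nu,m}\,\bar c_m=0.
\end{equation}

\section{The number of dominant monomials}

In this section and the next we fix a non-zero quadric $F\in I_2(\ell)\cap H_1\cap\cdots\cap H_e$, with envelope $\psi$.

\begin{lemma}\label{convex}
The function $\psi$ is convex, and its slopes are integers in the interval $[0,2(r-s)]$.
\end{lemma}

\begin{proof}
On each interval $[i,i+1]$, the function $\psi$ is a maximum of linear functions, hence convex. At a point $i\in\{1,\ldots,g\}$, its left slope is $n:=\min\{b^{i-1}_m:m\in\cA(i)\}$ and its right slope is $\max\{b^i_m:m\in\cA(i)\}$. Comparing orders at $p_{i-1}$ in (\ref{vertex}), we find two distinct cells $m\in\cA(i)$ with $b^{i-1}_m=n$. They have no index in common, and at most one entry changes from $b^{i-1}$ to $b^i$. So one of them has $b^i_m=n$, and the right slope is at least $n$. The bounds follow from $b^0_m\geq0$ and $b^g_m\leq2(r-s)$.
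\end{proof}

\begin{definition}
A \emph{piece} is a maximal interval $J\subset[0,g+1]$ on which $\psi$ is linear. We denote by $N$ the number of pieces. We let $\cA_J$ be the union of the sets $\cA(x)$ over all interior points $x$ of $J$. The elements of $\cA:=\bigcup_J\cA_J$ are the \emph{dominant} cells of $F$.
\end{definition}

Since $f_m\leq\psi$ and $f_m$ is concave, we have the following property.
\begin{quote}
$(*)$ If $m\in\cA(x)$ and $x$ is interior to a piece of slope $n$, then all slopes of $f_m$ to the left of $x$ are at least $n$, and all slopes to the right of $x$ are at most $n$.
\end{quote}
As the slopes of the pieces increase strictly, $(*)$ implies that the sets $\cA_J$ are pairwise disjoint.

\begin{proposition}\label{lower}
We have $|\cA|\geq g+e+N+1$.
\end{proposition}

\begin{proof}
We call $x_1,\ldots,x_e,1,\ldots,g$ the \emph{test points}. Let $J$ be a piece of slope $n$, and let $y_1<\cdots<y_T$ be the test points in its interior, where $T\geq0$. We claim that
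\begin{equation}\label{block}
|\cA_J|\geq T+2.
\end{equation}
At most $N-1$ of the $g+e$ test points are endpoints of pieces. Summing (\ref{block}) over $J$ therefore gives $|\cA|\geq g+e-(N-1)+2N$, as required.

To prove the claim, we choose a non-integral interior point $y_0$ of $J$ to the left of $y_1,\ldots,y_T$. For $0\leq\nu\leq T$ we set $\cA_\nu:=\cA(y_0)\cup\cdots\cup\cA(y_\nu)$. We regard (\ref{edge}) at $y_0$, together with (\ref{vertex}) or (\ref{hyper}) at $y_1,\ldots,y_\nu$, as linear equations in unknowns indexed by $\cA_\nu$. Let $W_\nu\subset\CC^{\cA_\nu}$ be their space of solutions. It contains the vector $(\bar c_m)$, all of whose coordinates are non-zero. It is thus enough to prove that
$$\dim W_\nu\leq|\cA_\nu|-\nu-1.$$
This is clear for $\nu=0$. For the inductive step we must show that the equation at $y_\nu$ does not vanish identically on $W_{\nu-1}\times\CC^{\cA_\nu\setminus\cA_{\nu-1}}$. If $\cA_\nu\neq\cA_{\nu-1}$ this is obvious, because each new unknown occurs in the equation with a non-zero coefficient.

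Suppose that $\cA_\nu=\cA_{\nu-1}$. Then each $m\in\cA(y_\nu)$ lies in $\cA(y_{\nu'})$ for some $\nu'<\nu$, and by $(*)$ the function $f_m$ has slope $n$ on $[y_{\nu'},y_\nu]$. Assume first that $y_\nu=i$ is an integer. Then $b^{i-1}_m=n$ for all $m\in\cA(i)$. The space $W_{\nu-1}$ is defined over $\Bbbk_{i-1}$ and contains $(\bar c_m)$. Hence it contains a $\Bbbk_{i-1}$-rational vector $(\zeta_m)$ with $\zeta_m\neq0$ for some $m\in\cA(i)$. Since $\gamma^{i-1}_m\in\Bbbk_{i-1}$, our choice of $u_i$ ensures that
$$\sum_{m\in\cA(i)}\zeta_m\gamma^{i-1}_m\sigma^i_m\neq0.$$
If instead $y_\nu=x_\mu$, then $W_{\nu-1}$ is defined over the field generated by the $\eta_{\mu',m}$ with $\mu'<\mu$. The coefficients $\eta_{\mu,m}$ are linearly independent over this field, and the same argument applies.
\end{proof}

\section{Dominant monomials and the rank of a quadric}

We say that a cell $(j_2,j_2')$ lies \emph{inside} $(j_1,j_1')$ if $j_1<j_2$ and $j_2'<j_1'$. A \emph{nest} is a sequence of cells, each lying inside the previous one. Only the last cell of a nest can be diagonal.

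\begin{proposition}\label{minor}
If $\cA$ contains a nest of $h$ cells, then $\rk(F)\geq2h-1$. If none of these cells is diagonal, then $\rk(F)\geq2h$.
\end{proposition}

\begin{proof}
We set $\chi_j:=\psi/2-w_j$, and for $0\leq\alpha,\beta\leq r$ we define
$$M(\alpha,\beta):=\min_{x\in[0,g+1]}\bigl(\chi_\alpha(x)+\chi_\beta(x)\bigr).$$
Let $(F_{\alpha\beta})$ be the symmetric matrix of $F$. The inequalities $f_m\leq\psi$ say that
\begin{equation}\label{entries}
-\val(F_{\alpha\beta})\leq M(\alpha,\beta).
\end{equation}
If the cell with indices $\alpha,\beta$ belongs to $\cA(x)$, then (\ref{entries}) is an equality and the minimum $M(\alpha,\beta)$ is attained at $x$.

We first show that for $\alpha<\alpha'$ and $\beta>\beta'$ one has the Monge inequality
\begin{equation}\label{monge}
M(\alpha,\beta')+M(\alpha',\beta)\leq M(\alpha,\beta)+M(\alpha',\beta'),
\end{equation}
and that it is strict if the minima on the right are attained at points $x\neq x'$. The functions $\chi_\alpha-\chi_{\alpha'}$ and $\chi_{\beta'}-\chi_\beta$ are strictly increasing. If $x\leq x'$, we bound $M(\alpha,\beta')$ by evaluating at $x$ and $M(\alpha',\beta)$ by evaluating at $x'$. The left side of (\ref{monge}) minus the right side is then at most
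$$(\chi_{\beta'}-\chi_\beta)(x)-(\chi_{\beta'}-\chi_\beta)(x').$$
This number is non-positive, and it is negative if $x<x'$. If $x>x'$, we evaluate at $x'$ and $x$ respectively, and get the bound $(\chi_\alpha-\chi_{\alpha'})(x')-(\chi_\alpha-\chi_{\alpha'})(x)<0$.

Next we note that a non-diagonal dominant cell $m$ belongs to $\cA(x)$ for infinitely many $x$. Indeed, suppose that $m\in\cA(x)$ with $x$ interior to a piece of slope $n$. The slopes of $f_m$ are integers and drop by at most one at $x$. By $(*)$, one of the two slopes at $x$ equals $n$, so $f_m=\psi$ on an interval.

Let $\alpha_1<\cdots<\alpha_R$ be the indices occurring in the nest. Thus $R=2h-1$ if the last cell is diagonal, and $R=2h$ otherwise. We put $\beta_\nu:=\alpha_{R+1-\nu}$. Each pair $\alpha_\nu,\beta_\nu$ forms a dominant cell, and at most one of these pairs is diagonal. So the minima $M(\alpha_\nu,\beta_\nu)$ are attained at $R$ distinct points.

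Any permutation $\pi\neq\mathrm{id}$ can be turned into the identity by successively exchanging inverted pairs. By (\ref{monge}), no exchange decreases $\sum_\nu M(\alpha_\nu,\beta_{\pi(\nu)})$, and the last exchange increases it strictly. Together with (\ref{entries}), this shows that $\prod_\nu F_{\alpha_\nu\beta_\nu}$ is the unique term of least valuation in the expansion of $\det(F_{\alpha_\nu\beta_\mu})$. This $R\times R$ minor is therefore non-zero.
\end{proof}

Proposition \ref{minor} already bounds $|\cA|$ by the dimension of the space of matrices of rank at most $k$. To obtain a sharp estimate we have to gain one unit for each of the $2(r-s)+1-N$ integers in $[0,2(r-s)]$ which is not a slope of $\psi$.

\begin{proposition}\label{upper}
Suppose that $\rk(F)\leq k$, where $3\leq k\leq r+1$, and that either $k\geq4$ or $s=0$. Then
$$|\cA|+2(r-s)+1-N\leq\binom{r+2}{2}-\binom{r-k+2}{2}.$$
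\end{proposition}

\begin{proof}
We set $h:=\lfloor k/2\rfloor$. Let $\cT$ be the set of all cells if $k$ is even, and the set of non-diagonal cells if $k$ is odd. By Proposition \ref{minor}, the set $\cA\cap\cT$ contains no nest of $h+1$ cells. We enlarge it to a subset $\cS\subset\cT$ which is maximal with this property. We let $\cS^+$ be the union of $\cS$ and the cells not in $\cT$, so that $\cA\subset\cS^+$.

\smallskip
\noindent\textbf{(i) The size of $\cS^+$.} The cells $(j,j')\in\cT$ with a given sum $j+j'$ form a nest, so at most $h$ of them lie in $\cS$. A cell of this nest is among its first $h$ members exactly when $j<h$ or $j'>r-h$. Hence $|\cT\setminus\cS|$ is at least the number of cells of $\cT$ with $h\leq j\leq j'\leq r-h$. For both parities of $k$ this number is $\binom{r-k+2}{2}$. Thus
$$|\cS^+|\leq\binom{r+2}{2}-\binom{r-k+2}{2}.$$

\noindent\textbf{(ii) The missing slopes.} Let $l\in[0,2(r-s)]$ be an integer which is not a slope of $\psi$. There is a unique point $y_l\in[0,g+1]$ such that $\psi$ has slopes less than $l$ to its left and greater than $l$ to its right. We define $i(l)$ by $y_l\in(i(l),i(l)+1]$, or $i(l):=0$ if $y_l=0$, and set
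$$\cB_l:=\{m:b^{i(l)}_m=l\}.$$
If $l<l'$, then $i(l)\leq i(l')$, hence $b^{i(l)}_m\geq b^{i(l')}_m$ for every $m$. So the sets $\cB_l$ are pairwise disjoint.

They are also disjoint from $\cA$. Indeed, let $m\in\cA(x)$ with $x$ interior to a piece of slope $n$. If $n>l$, then $y_l<x$, and $(*)$ gives $b^{i(l)}_m\geq n>l$. If $n<l$, then $y_l>x$, and $(*)$ gives $b^{i(l)}_m\leq n<l$. In view of (i), it remains to show that every $\cB_l$ meets $\cS^+$.

\smallskip
\noindent\textbf{(iii) Each $\cB_l$ meets $\cS^+$.} We write $b:=b^{i(l)}$ and identify a cell $(j,j')$ with the pair of integers $(b_j,b_{j'})$. Let $m_1,\ldots,m_P$ be all the pairs of integers $(x,y)$ with
$$b_0\leq x\leq y\leq b_r\quad\text{and}\quad x+y=l,$$
listed by increasing $x$. If $b$ is of type (I), then $2b_0\leq l\leq2b_r$, so $P\geq1$, and all the $m_p$ are cells of $\cB_l$. If $b$ is of type (II), then $2b_0+2\leq l\leq2b_r-2$, so $P\geq2$, and all the $m_p$ but at most one are cells of $\cB_l$. In the latter case $s>0$, hence $h\geq2$.

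For $m_p=(x,y)$, let $o(p)$ be the greatest length of a nest in $\cS$ whose cells satisfy $b_j<x$ and $b_{j'}>y$. Let $\iota(p)$ be the greatest length of a nest in $\cS$ whose cells satisfy $b_j>x$ and $b_{j'}<y$. We call $p$ \emph{free} if $o(p)+\iota(p)\leq h-1$. If $p$ is free and $m_p$ is a cell, then $m_p\in\cS^+$: either $m_p\notin\cT$, or $m_p\in\cS$ by maximality. It therefore suffices to find one free index in type (I), and two in type (II).

The function $o$ is non-decreasing with $o(1)=0$, and $\iota$ is non-increasing with $\iota(P)=0$. Moreover, for $1\leq p<P$ we have
$$o(p+1)+\iota(p)\leq h,\qquad o(p+1)\leq o(p)+1,\qquad\iota(p)\leq\iota(p+1)+1.$$
To see this, let $m_p=(x,y)$, so that $m_{p+1}=(x+1,y-1)$. The cells counted by $o(p+1)$ have $b_j\leq x$ and $b_{j'}\geq y$. They can be concatenated with a nest counted by $\iota(p)$, which gives the first inequality. All of them but the last have $b_j<x$ and $b_{j'}>y$, which gives the second. The third follows in the same way, by dropping the first cell of a nest counted by $\iota(p)$.

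Let $p$ be the largest index with $o(p)=0$, and let $p'$ be the smallest index with $\iota(p')=0$. By the first inequality both are free. This settles type (I), and also type (II) if $p\neq p'$. Suppose that $b$ is of type (II) and $p=p'$. Since $P\geq2$, one of the indices $p\pm1$ exists. By the last two inequalities it satisfies $o+\iota\leq1\leq h-1$, so it is a second free index.
\end{proof}

\section{The dimension of the rank loci}

\noindent\emph{Proof of Theorem \ref{main}.} We write $q:=q(g,r,d,k)$. By the Gieseker--Petri theorem \cite{G}, on a general curve $C$ we have $H^0(C,K_C\otimes A^{\otimes(-2)})=0$ for every line bundle $A$ with $h^0(A)\geq2$. In particular $h^0(L^{\otimes2})=2d+1-g$. Thus $Q_k(C,\ell)$ is cut out by at most $2d+1-g$ linear equations in the variety of quadrics of rank at most $k$, which is irreducible of codimension $\binom{r-k+2}{2}$ in $\PP(\Sym^2V)$. It follows that every component of $Q_k(C,\ell)$ has dimension at least $q$, and that $Q_k(C,\ell)\neq\emptyset$ if $q\geq0$. It remains to prove that
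\begin{equation}\label{goal}
\dim Q_k(C,\ell)\leq\max\{q,-1\}.
\end{equation}

\noindent\textbf{(i) $s\geq0$, and either $k\geq4$ or $s=0$.} The left side of (\ref{goal}) is upper semicontinuous on $\mathfrak G^r_d$. So it suffices to treat the pair $[C,\ell]$ of Proposition \ref{smoothing}, which we construct with $e:=\max\{q+1,0\}$. If (\ref{goal}) fails, the projective variety $Q_k(C,\ell)$ has dimension at least $e$, hence it meets $H_1\cap\cdots\cap H_e$ in a point $[F]$. Propositions \ref{lower} and \ref{upper} yield
$$\binom{r+2}{2}-\binom{r-k+2}{2}\geq(g+e+N+1)+\bigl(2(r-s)+1-N\bigr)=2d+2-g+e,$$
where we have used that $r-s=d-g$. This says that $q\geq e$, a contradiction.

\smallskip
\noindent\textbf{(ii) $s\geq1$ and $k=3$.} Since $C$ is integral, $I_2(\ell)$ contains no quadric of rank $1$ or $2$. A quadric of rank $3$ would give a decomposition $L=A^{\otimes2}\otimes\OO_C(D)$, with $h^0(A)\geq2$ and $D$ effective. Then $h^0(K_C\otimes A^{\otimes(-2)})\geq h^1(L)\geq s>0$, contrary to the Gieseker--Petri theorem. So $Q_3(C,\ell)$ is empty.

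\smallskip
\noindent\textbf{(iii) $s<0$.} Here $L$ is a general non-special line bundle with $h^0(L)=r+1-s$, and $V\subset H^0(L)$ is a general subspace. We fix $3\leq k'\leq k$ and apply (i) to the complete series $|L|$. The quadrics of rank exactly $k'$ containing $C$ in this series form a projective family which is empty or has dimension at most $q(g,r-s,d,k')$. Such a quadric lies in $\Sym^2V$ precisely when $V$ contains its $k'$-dimensional support. This is a condition of codimension $-sk'$ on the Grassmannian of subspaces $V$. Since
$$\binom{r+2}{2}-\binom{r-k'+2}{2}=k'(r+1)-\binom{k'}{2},$$
we have $q(g,r-s,d,k')+sk'=q(g,r,d,k')\leq q$. Counting dimensions in the incidence variety gives (\ref{goal}) for general $V$.

\smallskip
Finally, if $\rho=0$, the component of $\mathfrak G^r_d$ dominating $\cM_g$ is generically finite over $\cM_g$. Any dense open subset of it then contains all the $\mathfrak g^r_d$'s on a general curve. \hfill$\Box$

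\medskip
\noindent\emph{Proof of Corollary \ref{ranks}.} The case $k=r+1$ of Theorem \ref{main} shows that $\dim I_2(\ell)=\max\{0,\binom{r+2}{2}-(2d+1-g)\}$. The stated inequality is therefore equivalent to $q(g,r,d,k)\geq0$. Since $q(g,r,d,k)$ is strictly increasing in $k$, in this case $Q_k(C,\ell)$ contains quadrics of rank exactly $k$. It is then a proper linear section of the variety of symmetric matrices of size $r+1$ and rank at most $k$. That variety is arithmetically Cohen--Macaulay by \cite{Ku}, and has the stated degree by \cite{HT}. \hfill$\Box$

\medskip
\noindent\emph{Proof of Corollary \ref{divisors}.} When $\rho=0$, we have $\binom{r+2}{2}-(2d+1-g)=(r-1)(r-2s)/2$. In the first series $s=4a-1$, and this number equals $\binom{3a}{2}$. In the second series $s=3a+1$, and it equals $\binom{4a+2}{2}$. In both cases it equals $\binom{r-k+2}{2}$, so $q(g,r,d,k)=-1$ and Theorem \ref{main} applies. \hfill$\Box$

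\begin{remark}
Step (iii) in the proof of Proposition \ref{upper} uses that each sequence $b^i$ omits at most one integer. We were free to arrange this because Theorem \ref{main} concerns a general series. The limit of a special series need not have this property, which is one reason why our argument does not extend as it stands to all $\ell\in G^r_d(C)$ when $\rho>0$.
\end{remark}

\end{document}
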